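\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\EE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Capa}{Cap}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemm}[theor]{Lemma}
\newtheorem*{theora}{Theorem A}
\numberwithin{equation}{section}

\begin{document}

\title{Elliptic Measure at the Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$ and let $D_n$ be the supremum of the dimensions of harmonic measures in $\R^{n+1}$. We show that, in every bounded domain and for every divergence form elliptic operator with H\"older continuous real coefficients, elliptic measure is carried by a set of zero $D_n$-dimensional Hausdorff measure. In fact it is carried by a null set for the gauge $r^{D_n}\exp(c\sqrt{\log 1/r})$, and the square root cannot be replaced by a higher power. These are counterparts in space of the planar theorems of Wolff and Makarov, and they are new for the Laplacian. The passage to variable coefficients rests on a transference theorem: elliptic measure splits into pieces which, after $C^1$ changes of variable, are absolutely continuous with respect to harmonic measures.
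\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to determine, up to lower order terms, the Hausdorff gauge needed to carry the elliptic measure of an arbitrary domain in $\R^{n+1}$, $n\geq2$.

Recall that the dimension of a measure is the least Hausdorff dimension of a Borel set of full measure. Jones and Wolff \cite{JW} proved that planar harmonic measure has dimension at most $1$. The behaviour at this endpoint is also understood. Wolff \cite{Wo1} showed that harmonic measure in the plane lives on a set of $\sigma$-finite length. For simply connected domains, Makarov \cite{Ma1} found that the sharp gauge for absolute continuity is $r\exp(C\sqrt{\log\frac1r\,\log\log\log\frac1r})$. All these proofs use the subharmonicity of $\log|\nabla u|$ for harmonic $u$, which fails in space.

Let $D_n$ be the supremum of the dimensions of harmonic measures of domains in $\R^{n+1}$. Bourgain \cite{Bo} proved that $D_n<n+1$. The snowflakes of Wolff \cite{Wo2} and of Lewis, Verchota and Vogel \cite{LVV} give
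\begin{equation}\label{wolff}
D_n>n\qquad\text{for }n\ge2.
\end{equation}
Explicit upper bounds were obtained in \cite{BG} and \cite{ABG}, and a gap independent of the dimension in \cite{Gap} and \cite{BJ}. In the latter work, Badger and Jain characterize $D_n$ by an attained variational problem and prove the following.

\begin{theora}[\cite{BJ}]
We have $D_n<n+e^{-2}$ for all $n\ge 2$, and $D_2<2.083$.
\end{theora}

These results concern the exponent. They do not decide whether a harmonic measure can vanish on all sets of $\sigma$-finite $\HH^{D_n}$ measure, or how much smaller its carriers can be taken. We address both questions, for the operators studied by Prat, Puliatti and Tolsa \cite{PPT}. So let $L_A=-\mathrm{div}(A\nabla\cdot)$, where $A$ is a real matrix, not necessarily symmetric, which is bounded, uniformly elliptic and H\"older continuous in $\R^{n+1}$. Denote by $\omega^p_{L_A}$ the elliptic measure with pole $p$, and by $\HH^h$ the Hausdorff measure with gauge $h$. The main theorem is the following.

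\begin{theor}\label{teo1}
For each $n\ge2$ there is $c=c(n)>0$ with the following property. Set
$$h(r)=r^{D_n}\exp\Big(c\sqrt{\log\tfrac1r}\Big).$$
For every $A$ as above, every bounded domain $\Omega\subset\R^{n+1}$ and every $p\in\Omega$, there is a Borel set $E\subset\partial\Omega$ with $\omega^p_{L_A}(E)=1$ and $\HH^h(E)=0$. In particular, $\HH^{D_n}(E)=0$.
\end{theor}

No regularity of $\Omega$ is assumed. Note the contrast with the plane, where the disc shows that the critical Hausdorff measure of a carrier need not vanish. Theorem A is not used in the proof, but combined with Theorem \ref{teo1} it shows that $\omega^p_{L_A}$ has dimension less than $n+e^{-2}$, and less than $2.083$ in $\R^3$.

The square root in Theorem \ref{teo1} is optimal.

\begin{theor}\label{teo2}
Let $n\ge2$ and
$$h^*(r)=r^{D_n}\exp\Big(\sqrt{\log\tfrac1r}\,\big(\log\log\tfrac1r\big)^4\Big).$$
There are a bounded domain in $\R^{n+1}$, with harmonic measure $\omega$, and a compact set $F$ such that $\omega(F)>0$ and $\omega|_F\le C\,\HH^{h^*}$.
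\end{theor}

Thus all elliptic measures are singular with respect to the gauge $r^{D_n}\exp((\log\frac1r)^\beta)$ when $\beta<1/2$, and this is false when $\beta>1/2$. We do not compute $D_n$, and we do not close the logarithmic gap between $h$ and $h^*$.

Variable coefficients are handled by the next result.

\begin{theor}\label{teo3}
Let $n\geq 2$, let $A,\Omega,p$ be as in Theorem \ref{teo1}, and let $E$ be a Borel set with $\omega_{L_A}^p(E)>0$. There are a compact set $F\subset E$ with $\omega_{L_A}^p(F)>0$ and a bilipschitz $C^1$ map $\Phi:\R^{n+1}\to\R^{n+1}$ such that $\Phi_\sharp(\omega^p_{L_A}|_F)$ is absolutely continuous with respect to the harmonic measure of some bounded domain.
\end{theor}

In \cite{PPT}, the David--Semmes problem is solved for gradients of single layer potentials, and it is deduced that $\omega^p_{L_A}|_E$ is $n$-rectifiable whenever it is absolutely continuous with respect to $\HH^n|_E$ and $\HH^n(E)<\infty$. Theorem \ref{teo3} reduces this last statement to the harmonic case \cite{AHM}. In the plane, Guill\'en-Mola \cite{Gu} transferred dimension bounds to variable coefficients by means of quasiconformal maps. Our substitute is a Lusin type theorem for gradients in the spirit of Alberti \cite{Al}, followed by a perturbation estimate of the kind used in \cite{FKP}.

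The key to Theorems \ref{teo1} and \ref{teo2} is Proposition \ref{prop1}, which replaces the planar inequality $\int\log|\nabla G|\,d\omega\ge-C$ for the Green function $G$. It is derived from the definition of $D_n$, by showing that a function which violates it can be inserted into any other one. Inserting rescaled copies is the idea behind Wolff's snowflakes and fractal approximation (see \cite{Ma2}). As in \cite{BJ}, we work with subharmonic functions and their Riesz measures. This makes the insertion exact, so that only a bounded error is lost. The way back from subharmonic functions to domains is a variational version of the domain modifications of \cite{JW} and \cite{Wo1}. The scheme of the proof is given at the end of Section \ref{sec3}.

\section{Preliminaries}

\subsection{General notation}
We write
$$d=n+1\geq3,\qquad s=D_n,\qquad \gamma=s-d+2,\qquad q=\frac{\gamma}{d-2}.$$
By \eqref{wolff}, $1<\gamma\le2$. Unless otherwise stated, the constants in $\lesssim$ and $\approx$ depend only on $d$. Balls $B(x,r)$ are open, $\UU_t(E)$ is the closed $t$-neighborhood of $E$, and $r_j=e^{-j}$. We fix $\lambda=1/100$. A \emph{scale function} is a positive $\lambda$-Lipschitz function.

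We write $P\mu$ for the Newtonian potential, so that $-\Delta P\mu=\mu$, and $\mu_K$ for the equilibrium measure of a compact set $K$. For capacity, balayage and the domination principle we refer to \cite{La}.

\subsection{Subharmonic functions}
Throughout, $u$ is a non-negative subharmonic function in an open set, $\mu=\Delta u$, and $S(x,r)$ is the mean of $u$ on $\partial B(x,r)$. Jensen's formula reads
\begin{equation}\label{jensen}
S(x,r)=u(x)+\kappa\int_0^r\mu(B(x,t))\,t^{1-d}\,dt,
\end{equation}
where $\kappa$ is a dimensional constant. Together with the Poisson formula it gives, for $a>1$,
\begin{equation}\label{basic}
\sup_{B(x,r)}u+\frac{\mu(B(x,r))}{r^{d-2}}\lesssim_a S(x,ar),\qquad
\frac{S(x,ar)}{S(x,r)}\lesssim_a\frac{\mu(B(x,ar))}{\mu(B(x,r/2))}.
\end{equation}
For $x\in\supp\mu$ we set $f_j(x)=\log S(x,r_j)$ and
\begin{equation}\label{defY}
\begin{split}
Y(x,r)&=(1+q)\log S(x,r)-q\log\mu(B(x,r))\\
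&=\log\frac{S(x,r)}{r^\gamma}+q\log\frac{r^{d-2}S(x,r)}{\mu(B(x,r))}.
\end{split}
\end{equation}

\begin{lemm}\label{lemgrowth}
Suppose that $u(x)=0$ and $\mu(B(x,t))\le\theta(t)t^s$ for $t\le r$, where $\int_0^\tau\theta(t)t^{\gamma-1}dt\lesssim\theta(\tau)\tau^\gamma$ for all $\tau>0$. Then $S(x,r)\lesssim\theta(r)r^\gamma$. Moreover, $Y(x,r)\le C+\log\theta$ if $\theta$ is constant, and
$$Y(x,r)\le C+(1+q)\log\theta\big(\mu(B(x,r))^{1/s}\big)\qquad\text{if }\theta\ge1.$$
\end{lemm}

\begin{proof}
The first claim follows from \eqref{jensen}. With $m=\mu(B(x,r))$, the same formula gives $S(x,r)\lesssim\theta(\tau)\tau^\gamma+m\tau^{2-d}$ for all $\tau>0$. Take $\tau=(m/\theta)^{1/s}$ or $\tau=m^{1/s}$, and note that $(1+q)\gamma/s=q$.
\end{proof}

\subsection{Doubling on average}

\begin{lemm}\label{lemdoub}
Let $\mu$ be a Radon measure and let $E$ be a Borel set.
\begin{itemize}
\item[(a)] For $a\ge1$, $r>0$ and any scale function $\delta$,
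$$\int_E\frac{\mu(B(x,ar))}{\mu(B(x,r/a))}\,d\mu\lesssim_a\mu(\UU_{ar}(E)),\qquad
\int\frac{\mu(B(x,50\delta(x)))}{\mu(B(x,\lambda\delta(x)))}\,d\mu\lesssim\|\mu\|.$$
\item[(b)] If $E\subset B(z,r)$, $\rho:E\to(0,r]$ is measurable and $m>0$, then
$$\int_E\log_+\frac m{\mu(B(x,\rho(x)))}\,d\mu\lesssim m+\int_E\log\frac r{\rho}\,d\mu.$$
\end{itemize}
\end{lemm}

\begin{proof}
Covering $B(z,r)$ by balls of radius $t/2$, we get
$$\int_{B(z,r)}\frac{d\mu(x)}{\mu(B(x,t))}\lesssim \Big(\frac rt\Big)^d\qquad\text{for }t\le r.$$
Part (a) follows by Fubini, since $\delta\approx\delta(x)$ on $B(x,50\delta(x))$. Summing over dyadic $t$ also gives $\int_E(\rho/r)^{d+1}\mu(B(x,\rho))^{-1}d\mu\lesssim1$. Then (b) follows from $\log_+y\le y$.
\end{proof}

\subsection{Elliptic measure}
In a bounded domain $O$, elliptic measure is defined by $\int f\,d\omega^p_{L_A}=H_f(p)$ for smooth $f$, where $H_f\in f+W_0^{1,2}(O)$ solves $L_AH_f=0$. Measures with different poles are comparable. Enlarging the domain increases the measure of any subset of the common boundary. See \cite{HKM}. The Green function of the Laplacian, extended by zero and regularized, is non-negative and subharmonic off the pole. Its Riesz measure is harmonic measure, and it vanishes at almost every point for this measure.

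\section{The main propositions}\label{sec3}

The next result says that, on average, $Y$ cannot decrease by more than a constant, whatever the scale at which we stop.

\begin{prop}\label{prop1}
There is $R=R(d)\ge10$ such that the following holds. Let $0\le u\le U$ be subharmonic in $B(z,Rr)$. Let $0\le\chi\le1$ be $(L/r)$-Lipschitz and supported in $\bar B(z,r/2)$. Let $\delta$ be a scale function with $\delta\le\lambda r/2$ on $\supp\chi$. Then
$$\int\chi(x)\Big(Y(x,\delta(x))-\log\frac U{r^\gamma}\Big)\,d\mu(x)\ge-C_L\,U\,r^{d-2}.$$
\end{prop}

\begin{prop}\label{prop2}
If the constant $c=c(d)$ in the definition of $h$ is small enough, then for every non-negative subharmonic $u$,
$$\limsup_{r\to0}\frac{\mu(B(x,r))}{h(r)}=\infty\qquad\text{for $\mu$-a.e.\ $x$ with $u(x)=0$.}$$
\end{prop}

\begin{proof}[\bf Proof of Theorem \ref{teo1} using Theorem \ref{teo3} and Proposition \ref{prop2}]
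Let $\omega=\omega^p_{L_A}$, and let $E$ be the set where $\limsup_{r\to0}\omega(B(x,r))/h(r)=\infty$. By the $5r$-covering theorem, $\HH^h(E)=0$.

Suppose that $\omega(E^c)>0$, and apply Theorem \ref{teo3} to $E^c$. The measure $\nu=\Phi_\sharp(\omega|_F)$ has finite upper $h$-density on $\Phi(F)$, and $\nu\ll\omega'$ for some harmonic measure $\omega'$. At $\nu$-a.e.\ point, $\nu(B(x,r))/\omega'(B(x,r))$ has a positive limit. So $\omega'$ has finite upper $h$-density on a set of positive $\omega'$ measure. This contradicts Proposition \ref{prop2} for the Green function.
\end{proof}

\subsection{Scheme of the proof}
Theorem \ref{teo3} is proved in Section \ref{sec4}. In Section \ref{sec5} we show that any rate of vanishing of a non-negative subharmonic function, on a set of positive Riesz measure, is achieved by a Green function. This gives a version of Proposition \ref{prop1} with $q$ replaced by any $q'>q$ and with an uncontrolled constant. In Section \ref{sec6} a gluing argument makes the constant independent of $q'$.

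Section \ref{sec7} contains the proof of Proposition \ref{prop2}. By \eqref{wolff} and Rad\'o's theorem, $Y$ has to oscillate at a fixed proportion of all scales. By Proposition \ref{prop1} it behaves like a submartingale, so in $N$ scales it must climb to height about $\sqrt N$. Finally, in Section \ref{sec8} we find a function for which $Y$ has no drift, and we estimate its variance.

\section{The change of variable}\label{sec4}

\begin{lemm}\label{lemlusin}
Let $\omega$ be a finite measure, $\omega(E)>0$ and $0<\alpha<1$. Set $\beta=\alpha/(2+\alpha)$. There is a compact $F\subset E$ with $\omega(F)>0$ such that every $C^\alpha$ vector field $V$ coincides on $F$ with the gradient of a compactly supported $C^{1,\beta}$ function.
\end{lemm}

\begin{proof}
Translate the dyadic grid at random, and let $Q_k(x)$ be the cube of side $2^{-k}$ containing $x$. By Fubini and Borel--Cantelli, for some translation and $\omega$-a.e.\ $x$,
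$$\dist(x,\partial Q_k(x))\ge2^{-k(1+\alpha/2)}\qquad\text{for all large }k.$$
Choose a compact $F\subset E$ of positive measure, contained in one cube of side $2^{-k_0}$, on which this holds for all $k\ge k_0$. Let $c_k(x)$ be the center of $Q_k(x)$ and put
$$\psi(x)=\sum_{k\ge k_0}V(c_k(x))\cdot\big(c_{k+1}(x)-c_k(x)\big),\qquad x\in F.$$
For $x\ne y$ in $F$, let $k$ be the last index with $Q_k(x)=Q_k(y)$. Then $|x-y|\gtrsim2^{-k(1+\alpha/2)}$, and
$$|\psi(x)-\psi(y)-V(x)\cdot(x-y)|\lesssim_V2^{-k(1+\alpha)}\lesssim|x-y|^{1+\beta}.$$
Whitney's extension theorem \cite[Chapter VI]{St} finishes the proof.
\end{proof}

\begin{lemm}\label{lempert}
Let $O$ be a bounded domain and $\delta=\dist(\cdot,\partial O)$. Let $A$ be bounded and uniformly elliptic, with $|A-Id|\le C\delta^\beta$ in $O$ for some $\beta>0$. Then the elliptic measure of $L_A$ in $O$ is absolutely continuous with respect to harmonic measure.
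\end{lemm}

\begin{proof}
Here the constants may depend on $A$ and $O$. Fix $0\le\vartheta\in C_c^\infty(O)$ with $\int\vartheta=1$. Let $G\in W^{1,2}_0(O)$ solve $L_{A^T}G=\vartheta$, so that $G$ is bounded and positive. Set $\omega=\int\vartheta(y)\omega^y_{L_A}dy$. For smooth $f$ and any $w\in f+W_0^{1,2}(O)$,
\begin{equation}\label{green}
\int f\,d\omega=\int\vartheta w-\int A\nabla w\cdot\nabla G.
\end{equation}
Indeed, this is clear for $w=H_f$, and the right hand side does not change when an element of $W_0^{1,2}(O)$ is added to $w$.

We claim that
$$I:=\int|A-Id|^2\,\frac{|\nabla G|^2}G<\infty.$$
Testing the equation of $G$ with $\log_+(2^{3k}G)$ gives $\int_{\{G>2^{-3k}\}}|\nabla G|^2/G\lesssim k$. Let $Q$ be a Whitney cube of side $2^{-k}$, with $k$ large, which meets $\{G\le2^{-3k}\}$. By the inequalities of Harnack and Caccioppoli, $\int_Q|\nabla G|^2/G\lesssim2^{-k}|Q|$. Hence $I\lesssim1+\sum_kk\,2^{-2\beta k}<\infty$.

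Now let $0\le f\le1$ be smooth and let $w$ be its harmonic extension. Then $\int\nabla w\cdot\nabla G=0$ and $\int w\nabla w\cdot\nabla G=-\int G|\nabla w|^2$. Applying \eqref{green} to $f^2$ and $w^2$, we get
$$2\int G|\nabla w|^2\le1+2I^{1/2}\Big(\int G|\nabla w|^2\Big)^{1/2}.$$
So $\int G|\nabla w|^2\lesssim1$, uniformly in $f$. Applying \eqref{green} to $f$ and $w$, for any $t>0$ we obtain
$$\int f\,d\omega\le\int\vartheta w+C\int_{\{\delta>t\}}|\nabla w||\nabla G|+C\Big(\int_{\{\delta\le t\}}|A-Id|^2\frac{|\nabla G|^2}G\Big)^{1/2}.$$
Let $f$ decrease to the characteristic function of a compact set $E$ of harmonic measure zero. Then $w$ and $\nabla w$ tend to zero locally uniformly, so the first two terms disappear. Letting $t\to0$ gives $\omega(E)=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teo3}]
Take $F$ from Lemma \ref{lemlusin} for $\omega=\omega^p_{L_A}$. Let $A_s$ and $(a_{ij})$ be the symmetric and antisymmetric parts of $A$. By the lemma there are $C^{1,\beta}$ functions $\psi_{ijk}$, antisymmetric in the three indices, such that
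$$\partial_l\psi_{ijk}=\frac{\delta_{lk}a_{ij}+\delta_{li}a_{jk}+\delta_{lj}a_{ki}}{d-2}\qquad\text{on }F.$$
The matrix $B_{ij}=\sum_k\partial_k\psi_{ijk}$ is antisymmetric and divergence free, so $L_{A-B}=L_A$. Moreover $A-B=A_s$ on $F$.

By the lemma again, there is a $C^{1,\beta}$ map $\Phi$ with
$$D\Phi=(\det A_s)^{1/(2d-4)}A_s^{-1/2}\qquad\text{on }F.$$
Fix $x_0\in\supp(\omega|_F)$. We intersect $F$ with a small closed ball centered at $x_0$ and, outside this ball, we interpolate $\Phi$ with its affine approximation at $x_0$. Then $\Phi$ is a bilipschitz diffeomorphism of $\R^d$.

The measure $\Phi_\sharp\omega$ is the elliptic measure of $\Phi(\Omega)$ for the matrix $\widetilde A$ given by
$$\widetilde A\circ\Phi=|\det D\Phi|^{-1}D\Phi\,(A-B)\,D\Phi^T.$$
This matrix is $C^\beta$ and equals $Id$ on $\Phi(F)$. Redefine it to be $Id$ far from $\Phi(\Omega)$. Let $O$ be the component containing $\Phi(\Omega)$ of a large ball with $\Phi(F)$ removed. Then $\Phi_\sharp(\omega|_F)$ is dominated by the elliptic measure of $L_{\widetilde A}$ in $O$, and Lemma \ref{lempert} applies.
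\end{proof}

\section{The variational argument}\label{sec5}

Let $g$ be a non-decreasing positive function with $g(0+)=0$ and $g(2r)\le Cg(r)$. We say that $g$ is \emph{attained} if there are a non-negative subharmonic $u$ and a compact set $F$, with $\mu(F)>0$, such that $S(x,r)\le Cg(r)$ for all $x\in F$ and all small $r$. Only small values of $r$ matter.

\begin{lemm}\label{lemreal}
Suppose that $g$ is attained. Then there are a compact set $F$ and a family $\cS$ of closed Whitney cubes of $\R^d\setminus F$ such that $K=F\cup\bigcup_{Q\in\cS}Q$ is a compact subset of $B(0,2)$ and
\begin{itemize}
\item[(i)] $v:=1-P\mu_K\le Cg(\dist(\cdot,F))$,
\item[(ii)] $\sum_{Q\in\cS}\ell(Q)^{d-2}g(\ell(Q))<\infty$,
\item[(iii)] $\mu_K(F)>0$.
\end{itemize}
\end{lemm}

\begin{proof}
The constants may depend on $u$ and $g$, but not on the parameter $\Lambda\geq1$ below. Shrinking $F$ and rescaling, we may assume that $F\subset B(0,1)$ and that $u\lesssim g(\dist(\cdot,F))$ in $B(0,5)$. Write $g_Q=g(\ell(Q))$ and $h_Q=\ell(Q)^{d-2}g_Q$. Among all families $\cS$ of Whitney cubes contained in $B(0,2)$, we maximize
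$$\Capa\Big(F\cup\bigcup_{Q\in\cS}Q\Big)-\Lambda^2\sum_{Q\in\cS}g_Qh_Q.$$
A maximizer exists by compactness in the product topology. Indeed, the sum is lower semicontinuous. The capacity is continuous, by strong subadditivity and because $\Capa\UU_t(F)\to\Capa F$ as $t\to0$. Let $K$ be the resulting set. We will use that, for compact sets $K_1\subset K_2$,
\begin{equation}\label{capdif}
\Capa K_2-\Capa K_1=\int|\nabla(P\mu_{K_2}-P\mu_{K_1})|^2=\int(P\mu_{K_2}-P\mu_{K_1})\,d\mu_{K_2}.
\end{equation}

If $Q\subset B(0,2)$ is not in $\cS$, we compare $K$ with $K\cup Q$. The difference of the two potentials equals $v$ on $Q$. By \eqref{capdif} and Hardy's inequality, $\ell(Q)^{-2}\int_Qv^2\lesssim\Lambda^2g_Qh_Q$. So the mean of $v^2$ on $Q$ is at most $C\Lambda^2g_Q^2$. This bound is trivial for the cubes in $\cS$, and for those not contained in $B(0,2)$. Since $v$ is subharmonic, $v\lesssim\Lambda g(\dist(\cdot,F))$. This is (i).

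If $Q\in\cS$, we compare $K$ with the set $K'$ obtained by deleting $Q$ from $\cS$. The function $P\mu_K-P\mu_{K'}$ vanishes quasi-everywhere on $K'$. By the domination principle it is at most $P(\mu_K|_Q)$. By \eqref{jensen} for $v$ and by (i), $P(\mu_K|_Q)\lesssim\Lambda g_Q$ on $Q$. So \eqref{capdif} gives $\Lambda^2g_Qh_Q\lesssim\Lambda g_Q\,\mu_K(Q)$. Therefore
$$\sum_{Q\in\cS}h_Q\lesssim\Lambda^{-1},$$
which proves (ii).

To prove (iii), let $b=C\sum_{Q\in\cS}g_Q\eta_Q$, where $\eta_Q$ is a standard bump function equal to $1$ on $Q$ and supported in a slightly larger cube. For $C$ large, $b\ge u$ on $K$. Also $b=u=0$ on $F$ and $\|\Delta b\|_{L^1}\lesssim\Lambda^{-1}$. Let $\chi\in C_c^\infty(B(0,4))$ be non-negative and equal to $1$ on $B(0,3)$. Then $\Delta(\chi u)=\chi\mu+e$, where $e\in L^1$ vanishes in $B(0,3)$.

Put $\psi=\chi u-b$ and $\sigma=(|e|+|\Delta b|)\,dx$, and let $\sigma'$ be the balayage of $\sigma$ onto $K$. The function $P\sigma-\psi$ is the potential of a positive measure, and it is at least $P\sigma$ on $K$. Hence
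$$w:=P\sigma-\psi-P\sigma'\ge0,$$
with equality quasi-everywhere on $F$. By Kato's inequality for measures \cite{BP}, if $w\geq0$ and $\Delta w$ is a measure, then the part of $\Delta w$ which does not charge polar sets is non-negative on $\{w=0\}$. On $F$ we have $\Delta w=\sigma'-\mu$, and $\mu$ does not charge polar sets because $u$ is locally bounded. Thus $\sigma'(F)\ge\mu(F)$.

For $\Lambda$ large, $\|\Delta b\|_{L^1}<\mu(F)$. Then the balayage of $|e|\,dx$ must charge $F$. This balayage is an average of harmonic measures with poles outside $B(0,3)$, so it is at most a multiple of $\mu_K$. This gives (iii).
\end{proof}

Let $\Omega$ be the intersection of $B(0,3)$ with the unbounded component of $K^c$. On $K$, the harmonic measure $\omega$ of $\Omega$ is comparable to $\mu_K$. By (i), (iii) and \eqref{basic},
\begin{equation}\label{realized}
\omega(F)>0\qquad\text{and}\qquad\omega(B(x,r))\le Cr^{d-2}g(r)\quad\text{for $x\in F$ and small $r$}.
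\end{equation}
So the definition of $D_n$ implies that
\begin{equation}\label{notatt}
r^a\text{ is not attained if }a>\gamma.
\end{equation}
We will use statements of this kind in the following quantitative form.

\begin{lemm}\label{lemcomp}
Suppose that $a>0$ and that $r^a$ is not attained. Given $b\ge0$ and $\eta>0$, there is $T$ such that, for all $u$, $E$ and $j$,
$$\mu\big(\{x\in E:f_{j+i}(x)\le f_j(x)-ai+b\text{ for }0\le i\le T\}\big)\le\eta\,\mu(\UU_{20r_j}(E)).$$
\end{lemm}

\begin{proof}
By scaling and a covering argument, it suffices to treat $j=0$ and $E=B(0,1)$, with $\mu(B(0,10))$ on the right hand side. If this fails, for each $T$ there is $u_T$ with $\mu_T(B(0,10))=1$ whose exceptional set $E_T$ has measure at least $\eta$.

Fix $i$ with $e^{b-ai}\le1/2$. For $T\geq i$ and $x\in E_T$, \eqref{jensen} gives
$$S(x,1)\le2\big(S(x,1)-S(x,r_i)\big)\le C,$$
and then $S(x,8)\le C$. So the $u_T$ are uniformly bounded in $B(0,3)$. Along a subsequence, $u_T\to u$ in $L^1_{loc}(B(0,3))$ and $\mu_T|_{E_T}\to\nu$ weakly, with $0\ne\nu\le\Delta u$. Each $x\in\supp\nu$ is a limit of points of $E_T$, so $u\le Cr^a$ in $B(x,r)$ for small $r$. Thus $r^a$ is attained, which is a contradiction.
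\end{proof}

\section{The gluing argument}\label{sec6}

Let $\mathbb B=B(0,1)$ and $m_0=\Capa\bar B(0,1/2)$. Denote by $\mathcal C$ the class of pairs $(u,\delta)$ such that
\begin{itemize}
\item $u=1-P\mu\ge0$, where $\mu\geq0$ has mass $m_0$ and compact support in $\mathbb B$;
\item $\delta$ is a scale function on $\mathbb B$ with $\delta\le\lambda\dist(\cdot,\partial\mathbb B)$.
\end{itemize}
This class is not empty. Fix $q'\in(q,q+1]$. Define $Y'$ by the first line of \eqref{defY}, with $q'$ in place of $q$, and set
$$\EE(u,\delta)=\int Y'(x,\delta(x))\,d\mu(x).$$
This is a finite number, since $\delta$ is bounded below on $\supp\mu$.

\begin{lemm}\label{lemrough}
We have $\inf_{\mathcal C}\EE>-\infty$.
\end{lemm}

\begin{proof}
Let $\gamma'=(d-2)q'$ and fix $a\in(\gamma,\gamma')$. By \eqref{basic} and Lemma \ref{lemdoub}(a),
$$\EE(u,\delta)\ge\int\log\frac{S(x,\delta(x))}{\delta(x)^{\gamma'}}\,d\mu-C.$$
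By \eqref{notatt} we may apply Lemma \ref{lemcomp} with $b=0$ and a small $\eta$. Say that $j$ is \emph{fast} for $x$ if $f_{j+i}(x)\le f_j(x)-ai$ for $0\le i\le T$.

Start from $j=-2$, where $S(x,r_j)\ge1/2$. If $j$ is fast, move to $j+1$. Otherwise move to some $j+i$, with $i\le T$, such that $f_{j+i}>f_j-ai$. Stop as soon as $r_j\le\delta(x)$. This shows that
$$\log S(x,\delta(x))\ge a\log\delta(x)-CT-\sum_{j\geq-2\text{ fast},\ r_j>\delta(x)}\big(f_j(x)-f_{j+1}(x)\big).$$
By \eqref{basic} and Lemma \ref{lemdoub}(a),
$$\int_{\{\delta<r_j\}}(f_j-f_{j+1})^2\,d\mu\lesssim\mu(\{\delta<2r_j\}).$$
By Cauchy--Schwarz and Lemma \ref{lemcomp}, the integral of the above sum is then at most
$$C\eta^{1/2}\sum_{j\ge-2}\mu(\{\delta<2r_j\})\lesssim\eta^{1/2}\int\log\frac1\delta\,d\mu.$$
The lemma follows if $\eta$ is small in terms of $\gamma'-a$.
\end{proof}

\begin{lemm}\label{lemglue}
There is $R=R(d)\geq10$ with the following property. Let $0\le w\le1$ be subharmonic in $B(0,R)$. Let $\rho\le\lambda/2$ be a scale function on $\bar B(0,1)$ which equals $\lambda/2$ on $\partial B(0,1)$. If $Y_w$ denotes the function \eqref{defY} for $w$, then
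$$\int_{B(0,1)}Y_w(x,\rho(x))\,d\Delta w(x)\ge-C(d).$$
\end{lemm}

\begin{proof}
Let $J$ be the same integral with $q'$ in place of $q$, and suppose that $J<0$. For every $(u,\delta)\in\mathcal C$ we will construct $(\tilde u,\tilde\delta)\in\mathcal C$ with
\begin{equation}\label{goal}
\EE(\tilde u,\tilde\delta)\le\EE(u,\delta)+C+c_*J,
\end{equation}
where $C$ and $c_*>0$ depend only on $d$. By Lemma \ref{lemrough} this forces $J\ge-C/c_*$. Letting $q'\to q$ then proves the lemma.

\vspace{2mm}
\noindent{\bf Choice of the balls.}
By Lemma \ref{lemdoub}(a), half of the mass of $\mu$ lies on points $x\in\supp\mu$ such that
$$\mu(B(x,50\delta(x)))\le C_0\,\mu(B(x,\delta(x))),$$
with $C_0=C_0(d)$. Among the balls $B(x,20\delta(x))$ centered at these points, take a maximal disjoint family. It is finite. If $x_i$ are its centers, the balls $B(x_i,50\delta(x_i))$ cover all the points considered. Hence $m_i:=\mu(B(x_i,\delta(x_i)))$ satisfies $\sum_im_i\approx1$.

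We will modify $u$ inside each $B(x_i,13\delta(x_i))$. Differences of values of $Y'$ are invariant under scaling. So we describe the modification in coordinates in which $x_i=0$ and $\delta(x_i)=1$. We write $B_r=B(0,r)$ and $m=\mu(B_1)$, so that $\mu(B_{50})\lesssim m$.

\vspace{2mm}
\noindent{\bf Smoothing.}
Let $\varphi=|B_3|^{-1}\chi_{B_3}$ and $\mu_1=\mu|_{B_{10}}$, and set
$$u_1=u+P(\mu_1-\mu_1*\varphi).$$
Then $u_1$ is subharmonic, $u_1\ge u$, and $u_1=u$ outside $B_{13}$. Also $u_1\gtrsim m$ in $B_1$. The density of $\Delta u_1$ is at most $Cm$ in $B_{10}$, and at least $m/|B_3|$ in $B_1$. By Harnack's inequality,
$$u_1\approx U:=u_1(0)\gtrsim m\qquad\text{in }\bar B_1.$$
By \eqref{jensen} for $u_1$, we have $S(0,40)\lesssim U$. Hence any non-negative subharmonic function which equals $u$ outside $B_{13}$ is at most $CU$ in $B_{30}$.

Note that $U=(u*\varphi)(0)$. For $x\in B_{20}$, \eqref{jensen} and \eqref{basic} give
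$$U\lesssim S(x,25)\lesssim S(x,\delta(x))+m,\qquad S(x,\delta(x))\gtrsim\mu(B(x,1/4)).$$
Put $y_0=(1+q')\log U-q'\log m$. From Lemma \ref{lemdoub}(b) we deduce that
\begin{equation}\label{old}
\int_{B_{20}}Y'(x,\delta(x))\,d\mu\ge y_0\,\mu(B_{20})-Cm.
\end{equation}

\vspace{2mm}
\noindent{\bf Insertion of $w$.}
Let $\sigma_t$ be the uniform measure of mass $3^{-d}m$ on $B_t$. Note that $\sigma_1\le\Delta u_1$. Define $t$ by $t^{d-2}=c_1m/U$, with $c_1=c_1(d)$ small, and set
$$u_2=u_1-P(\sigma_t-\sigma_1).$$
This function is subharmonic, continuous in $B_2$, and equal to $u_1$ outside $B_1$. If $c_1$ is small enough, then $t\le1/2$ and $P(\sigma_t-\sigma_1)\gtrsim mt^{2-d}=U/c_1$ in $B_t$. So we may fix $c_1$ such that $u_2<0$ in $B_t$.

On the other hand, $P(\sigma_t-\sigma_1)\lesssim m|x|^{2-d}$. Hence there are dimensional constants $C_1\geq3$ and $c_2>0$ such that, with $t'=\min(1,C_1t)$, we have $u_2\ge2c_2U$ for $t'\le|x|\le1$. Take $R=4C_1$ and define
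$$\tilde u(x)=\begin{cases}\max\big(u_2(x),\,c_2U\,w(4x/t)\big)&\text{if }|x|<t',\\ u_2(x)&\text{if }|x|\ge t'.\end{cases}$$
Then $\tilde u$ is non-negative and subharmonic, it equals $u$ outside $B_{13}$, and it is a rescaled copy of $w$ in $B_t$. Its Riesz measure $\tilde\mu$ satisfies $\tilde\mu(B_{20})=\mu(B_{20})$.

Define the scale function
$$\delta_i^*(x)=\tfrac t4\,\rho(4x/t)\quad\text{for }|x|\le\tfrac t4,\qquad \delta_i^*(x)=\lambda\big(|x|-\tfrac t8\big)\quad\text{for }|x|\ge\tfrac t4.$$
It is smaller than $\lambda\delta$ in $B_{t/4}$ and larger than $\lambda\delta$ outside $B_2$. We perform this construction for every $i$, and we set $\tilde\delta=\min(\lambda\delta,\min_i\delta_i^*)$. Then $(\tilde u,\tilde\delta)\in\mathcal C$.

\vspace{2mm}
\noindent{\bf Estimate of the new energy.}
Let $\widetilde Y'$ be the function $Y'$ for $\tilde u$. In $B_{t/4}$, the measure $\tilde\mu$ is the image of $\Delta w$ multiplied by $c_2U(t/4)^{d-2}=c_3m$, where $c_3=c_3(d)$. So, by scaling,
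$$\int_{B_{t/4}}\big(\widetilde Y'(x,\tilde\delta(x))-y_0\big)\,d\tilde\mu\le c_3mJ+Cm.$$
In $B_{20}\setminus B_{t/4}$ we have $\tilde\delta\approx\min(|x|,1)$ and, since $\tilde u\lesssim U$ in $B_{30}$,
$$\widetilde Y'(x,\tilde\delta(x))-y_0\le C+q'\log\frac m{\tilde\mu(B(x,\tilde\delta(x)))}.$$
We apply Lemma \ref{lemdoub}(b) twice. On $\bar B_{t'}\setminus B_{t/4}$ we take $r=2t'$ and use that $\tilde\delta\approx t'$. On $B_{20}\setminus\bar B_{t'}$ we take $r=20$ and use that $\tilde\mu$ has density at most $Cm$ in $B_{10}\setminus\bar B_{t'}$. Both integrals are at most $Cm$. Together with \eqref{old}, this shows that the contribution of $B_{20}$ to the energy changes by at most $c_3mJ+Cm$.

Finally, outside all the balls $B(x_i,20\delta(x_i))$ we have $\tilde\mu=\mu$ and
$$\widetilde Y'(x,\tilde\delta(x))=Y'(x,\lambda\delta(x))\le Y'(x,\delta(x))+q'\log\frac{\mu(B(x,\delta(x)))}{\mu(B(x,\lambda\delta(x)))}.$$
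The last term has bounded integral, by Lemma \ref{lemdoub}(a). Summing over $i$ gives \eqref{goal}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop1}]
By scaling, we may take $z=0$ and $r=U=1$. For $0<\tau<\max\chi$ let $E_\tau=\{\chi\ge\tau\}$. We apply Lemma \ref{lemglue} with
$$\rho=\min\big(\lambda/2,\ \max(\delta,\lambda\dist(\cdot,E_\tau))\big).$$
On $E_\tau$ we have $\rho=\delta$. Off $E_\tau$ we have $Y(x,\rho)\le-q\log\mu(B(x,\rho))$ and $\rho\gtrsim\min(1,(\tau-\chi)/L)$. Since $\mu(B(0,1))\lesssim1$, Lemma \ref{lemdoub}(b) yields
$$\int_{E_\tau}Y(x,\delta(x))\,d\mu\ge-C-C\int_{B(0,1)}\log_+\frac L{|\tau-\chi|}\,d\mu.$$
It remains to integrate in $\tau$.
\end{proof}

\section{Proof of Proposition \ref{prop2}}\label{sec7}

\subsection{The critical power is not attained}

The first step in the next proof is related to the singularity theorem of Tolsa \cite{To} for sets of codimension smaller than one.

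\begin{lemm}\label{lemcrit}
The function $r^\gamma$ is not attained.
\end{lemm}

\begin{proof}
Suppose that it is, and take $F$, $\cS$, $K$ and $v$ from Lemma \ref{lemreal}. In this proof $\mu=\mu_K$, the functions $S$ and $Y$ refer to $v$, and the constants may depend on $v$. We claim that
\begin{equation}\label{zerodens}
\mu(B(x,r))=o(r^s)\qquad\text{for $\mu$-a.e.\ }x\in F.
\end{equation}
Otherwise there are a $\mu$-density point $x$ of $F$ and radii $t_k\to0$ with $\mu(B(x,t_k))\gtrsim t_k^s$. A subsequence of $t_k^{-\gamma}v(x+t_k\,\cdot)$ converges to a subharmonic $v_\infty\geq0$ with $\Delta v_\infty\ne0$. Since $x$ is a density point, each point of $Z=\supp\Delta v_\infty$ is a limit of points of the rescaled sets $F$. Hence $v_\infty\lesssim\dist(\cdot,Z)^\gamma$, and so $|\nabla v_\infty|\lesssim\dist(\cdot,Z)^{\gamma-1}$ off $Z$.

As $\gamma>1$, the function $v_\infty$ is $C^1$. It is harmonic off its zero set. By the theorem of Rad\'o type due to Kr\'al \cite{Kr}, a function with these two properties is harmonic. This contradiction proves \eqref{zerodens}.

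Let $\delta_r=\max(r,\lambda\dist(\cdot,F))$. Proposition \ref{prop1}, with a fixed $\chi$ equal to $1$ on $K$, gives
\begin{equation}\label{low}
\int Y(x,\delta_r(x))\,d\mu\ge-C\qquad\text{for all small }r.
\end{equation}
By Lemma \ref{lemgrowth} and \eqref{zerodens}, on $F$ the function $Y(\cdot,r)$ is bounded above and tends to $-\infty$ almost everywhere. So $\int_FY(x,r)\,d\mu\to-\infty$.

If $Q\in\cS$ and $\ell(Q)\ge r$, then on $Q$ we have $\delta_r\approx\ell(Q)$ and
$$Y(x,\delta_r)\le C+q\log\frac{\ell(Q)^s}{\mu(B(x,\delta_r))}.$$
By Lemma \ref{lemdoub}(b), $\int_QY(x,\delta_r)_+\,d\mu\lesssim\ell(Q)^s$. The sum over $Q$ is finite, by Lemma \ref{lemreal}(ii).

The other cubes lie in $\UU_{Cr}(F)$. Comparing with a nearest point of $F$, on them we have
$$Y(x,\delta_r)\le C+q\log\frac{\mu(B(x,C'r))}{\mu(B(x,r))},$$
and this has bounded integral by Lemma \ref{lemdoub}(a). So \eqref{low} fails for small $r$.
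\end{proof}

\subsection{Steep scales}

We say that $j$ is \emph{steep} for $x$ if $f_{j+i}(x)\le f_j(x)-i$ for all $i\ge0$. The next lemma is a version of that of Pliss \cite{Pl}.

\begin{lemm}\label{lemsteep}
Let $F\subset\supp\mu$ be compact, with $\mu(F)>0$, and suppose that $S(x,r)\le Cr^{(1+\gamma)/2}$ for $x\in F$ and small $r$. There is $c_0=c_0(d)>0$ such that, for each large $j_0$ and all sufficiently large $N$,
$$\sum_{j=j_0}^N\mu(\{x\in F:j\text{ is steep for }x\})\ge c_0N\mu(F).$$
\end{lemm}

\begin{proof}
The sequence $\max_{i\ge j}(f_i(x)+i)$ is non-increasing in $j$. It decreases only at steep $j$, and then by at most $f_j-f_{j+1}$. At $j=j_0$ it is bounded below on $F$, and at $j=N$ it is at most $-(\gamma-1)N/2+O(1)$. So the sum of $f_j-f_{j+1}$ over the steep $j\in[j_0,N]$ is at least $(\gamma-1)N/3$. For large $j$ we have $\int_F(f_j-f_{j+1})^2d\mu\lesssim\mu(F)$, by \eqref{basic} and Lemma \ref{lemdoub}(a). The lemma follows by Cauchy--Schwarz.
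\end{proof}

\subsection{The counting argument}

The argument below imitates the counting of upcrossings for a submartingale.

Suppose that Proposition \ref{prop2} fails for some $c\le1$. Recall that $\liminf_{r\to0}r^{-d}\mu(B(x,r))>0$ for $\mu$-a.e.\ $x$. So there is a compact set $F$, with $\mu(F)>0$ and diameter as small as we wish, such that $u=0$ on $F$ and
$$r^{d+1}\le\mu(B(x,r))\le C_F\,h(r)\qquad\text{for $x\in F$ and small $r$.}$$
Fix a small neighborhood $\UU$ of $F$ with $\mu(\UU)\le2\mu(F)$, and then a large $j_0$. We will let $N\to\infty$. Terms written $O(\cdot)$ may depend on $u$, $F$ and $j_0$, but not on $N$.

\vspace{2mm}
\noindent{\bf The size of $Y$.}
By Lemma \ref{lemgrowth}, for $x\in F$ and small $r\ge r_{2N}$,
\begin{equation}\label{upF}
Y(x,r)\le Cc\sqrt N+O(1).
\end{equation}
Let $\delta_j=\max(r_j,\lambda\dist(\cdot,F))$ for $j_0\le j\le2N$. Given $x\in\UU$, let $x'$ be a nearest point of $F$ and write $\delta=\delta_j(x)$. By \eqref{basic},
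$$Y(x,\delta)\le Y(x',202\delta)+C+q\log\frac{\mu(B(x,302\delta))}{\mu(B(x,\delta))}.$$
The last quotient is bounded by a sum of $O(N)$ quotients as in the first inequality of Lemma \ref{lemdoub}(a). By \eqref{upF} and the concavity of the logarithm,
\begin{equation}\label{up}
\int_\UU Y(x,\delta_j(x))_+\,d\mu\le Cc\sqrt N\mu(F)+O(\log N).
\end{equation}
Proposition \ref{prop1}, with a fixed Lipschitz function $\chi_F\le\chi\le\chi_\UU$, now gives
\begin{equation}\label{down}
\int_FY(x,r_j)_-\,d\mu\le Cc\sqrt N\mu(F)+O(\log N).
\end{equation}

\vspace{2mm}
\noindent{\bf Good pairs.}
Fix an integer $k_0$ with $e^{k_0}\ge8R$. Let $M\ge4k_0$ be a dimensional constant to be chosen. Say that $(x,j)\in F\times\mathbb Z$ is \emph{good} if
$$f_{j+1}(x)\le f_j(x)-\tfrac12\qquad\text{and}\qquad f_{j-k_0}(x)\le f_j(x)+M.$$
Its \emph{level} is $y(x,j)=f_j(x)+\gamma j$. By \eqref{jensen} and \eqref{basic}, a good pair with level $y$ satisfies
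\begin{equation}\label{good}
\begin{gathered}
\sup_{B(x,4Rr_j)}u\lesssim e^yr_j^\gamma,\qquad |Y(x,r_j)-y|\lesssim1,\\
\mu(B(x,r_j))\approx\mu(B(x,10r_j))\approx e^yr_j^s.
\end{gathered}
\end{equation}

We measure subsets of $F\times\{j_0,\dots,N\}$ by the product of $\mu$ and counting measure. By Lemma \ref{lemsteep}, the steep pairs have measure at least $c_0N\mu(F)$. We discard three subsets of them.
\begin{itemize}
\item[(a)] The pairs with $f_{j-k_0}>f_j+M$. By \eqref{basic} and Lemma \ref{lemdoub}(a), their measure is at most $CM^{-1}N\mu(F)$. We fix $M$ so that this is at most $c_0N\mu(F)/6$.
\item[(b)] The pairs with $y(x,j+i)\le y(x,j)+b$ for all $0\le i\le T$. Here $b\ge2k_0$ is a dimensional constant to be chosen below. By Lemmas \ref{lemcrit} and \ref{lemcomp}, their measure is at most $c_0N\mu(F)/6$ for a suitable $T=T(d,b)$.
\item[(c)] The pairs with $Y(x,r_j)<-\sqrt{cN}$. By \eqref{down}, their measure is at most $c_0N\mu(F)/6$ if $c$ is small and $N$ is large.
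\end{itemize}
The set $\mathcal P$ of the remaining steep pairs has measure at least $c_0N\mu(F)/2$. Each $(x,j)\in\mathcal P$ is good. By (c), \eqref{upF} and \eqref{good}, it satisfies $|y(x,j)|\lesssim\sqrt{cN}$.

We claim that for each $(x,j)\in\mathcal P$ there is $j'$ such that
\begin{equation}\label{rise}
j+k_0\le j'\le j+3T,\qquad(x,j')\text{ is good},\qquad y(x,j')>y(x,j)+b.
\end{equation}
By (b) there is $i\le T$ with $y(x,j+i)>y(x,j)+b$. Let $j'$ maximize
$$p(l)=y(x,l)-(\gamma-\tfrac12)\,|l-j-i|,\qquad l\ge j.$$
Since $j$ is steep, $p(l)\le y(x,j)-\frac12(l-j)+\frac32i$. So the maximum exists and $j'\le j+3T$. Clearly $y(x,j')\ge p(j+i)>y(x,j)+b$. As $f_l$ is non-increasing in $l$, this implies $j'\ge j+b/2\geq j+k_0$. Finally, the inequalities $p(j'+1)\le p(j')$ and $p(j'-k_0)\le p(j')$ show that $(x,j')$ is good. This proves \eqref{rise}.

\vspace{2mm}
\noindent{\bf Points which never return to a lower level.}
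For $k\in\mathbb Z$, let $\mathcal L_k$ be the family of balls $B(z,r_i)$ such that $(z,i)$ is good, $j_0\le i\le N$ and $y(z,i)\le k$. Let $i_k(\xi)$ be the largest $i$ such that $\xi$ lies in a ball of $\mathcal L_k$ of radius $r_i$, or $-\infty$ if there is none. Write $Y^*(\xi)=Y(\xi,\delta_{2N}(\xi))$.

We claim that, if $b=b(d)$ is large enough, then every good pair $(x,j')$ with $j_0\le j'\le N+3T$ and $y(x,j')\ge k+b-1$ satisfies
\begin{equation}\label{ruin}
\mu(B(x,r))\le\int_{B(x,2r)\cap\{i_k\le j'+1\}}(Y^*-k)_+\,d\mu,\qquad r=r_{j'}.
\end{equation}
Consider the balls of $\mathcal L_k$ with radius at most $r_{j'+2}$ which meet $B(x,2r)$. Select from them, by decreasing radius, disjoint balls $B_l=B(z_l,\rho_l)$. Then each ball considered has radius at most $\rho_l$ and is contained in $3B_l$, for some $l$. For $t\in[5,6]$ put
$$\delta^t(\xi)=\max\Big(\delta_{2N}(\xi),\ \lambda\max_l\big(t\rho_l-|\xi-z_l|\big)\Big).$$
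This is a scale function, and $\delta^t\le2\lambda r$ in $\bar B(x,2r)$. If $\xi\in B(x,2r)$ and $i=i_k(\xi)\ge j'+2$, then $\delta_{2N}(\xi)\le\lambda r_i<\delta^t(\xi)$. So, within $B(x,2r)$, the equality $\delta^t=\delta_{2N}$ implies $i_k\le j'+1$.

Let $\chi$ be a $(1/r)$-Lipschitz function between $\chi_{B(x,r)}$ and $\chi_{B(x,2r)}$. By Proposition \ref{prop1}, with radius $4r$, and by \eqref{good},
$$\int\chi\,\big(Y(\xi,\delta^t(\xi))-k\big)\,d\mu\ge(b-C)\,\mu(B(x,r)).$$
At a point where $\delta^t(\xi)=\lambda(t\rho_l-|\xi-z_l|)$, the estimates \eqref{good} for $B_l$ give
$$Y(\xi,\delta^t(\xi))-k\le C+q\log\frac{\mu(B_l)}{\mu(B(\xi,\delta^t(\xi)))}.$$
By Lemma \ref{lemdoub}(b), these points contribute at most
$$C\mu(B_l)+C\int_{6B_l}\log_+\frac{\rho_l}{\big|t\rho_l-|\xi-z_l|\big|}\,d\mu(\xi).$$
The mean of this expression over $t\in[5,6]$ is at most $C\mu(B_l)$. Moreover, $\sum_l\mu(B_l)\le\mu(B(x,3r))\lesssim\mu(B(x,r))$. So the right hand side of \eqref{ruin} is at least $(b-C')\mu(B(x,r))$, with $C'=C'(d)$. We fix $b\ge C'+1$, and \eqref{ruin} follows.

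\vspace{2mm}
\noindent{\bf End of the proof.}
Let $E_{k,j'}$ be the set of those $x$ for which there is $j$ such that $(x,j)\in\mathcal P$, \eqref{rise} holds, and $k=\lceil y(x,j)\rceil$. For such $x$ and $j$ we have $B(x,2r_{j'})\subset B(x,r_j)\in\mathcal L_k$. Hence $i_k\ge j'-3T$ on $B(x,2r_{j'})$. Summing \eqref{ruin} over a maximal $r_{j'}$-separated subset of $E_{k,j'}$, we get
$$\mu(E_{k,j'})\lesssim\int_{\UU\cap\{j'-3T\le i_k\le j'+1\}}(Y^*-k)_+\,d\mu.$$
For fixed $k$, each point belongs to at most $3T+2$ of these domains of integration. Only values $|k|\lesssim\sqrt{cN}$ occur, and each $j'$ comes from at most $3T$ values of $j$. Using \eqref{up}, we conclude that
$$\frac{c_0}2N\mu(F)\le3T\sum_{k,j'}\mu(E_{k,j'})\lesssim T^2\sqrt{cN}\,\Big(\sqrt{cN}\,\mu(F)+O(\log N)\Big).$$
Letting $N\to\infty$ gives $c_0\lesssim T^2c$. Since $c_0$ and $T$ depend only on $d$, this is false for $c=c(d)$ small enough. This proves Proposition \ref{prop2}, and thus Theorem \ref{teo1}. \qed

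\section{Proof of Theorem \ref{teo2}}\label{sec8}

By \eqref{realized}, it suffices to show that $r^{2-d}h^*(r)$ is attained. We write $Y_j=Y(\cdot,r_j)$.

\subsection{A uniform version of the main inequality}

For constant scales, the error in Proposition \ref{prop1} can be bounded in terms of $\mu$ alone.

\begin{lemm}\label{lemunif}
Let $R_1=400R$ and $0<r'\le r$. Let $0\le\chi\le1$ be compactly supported and $(L/r)$-Lipschitz, and let $u\geq0$ be subharmonic near $\UU_{R_1r}(\supp\chi)$. Then
$$\int\chi\,\big(Y(x,r')-Y(x,r)\big)\,d\mu\ge-C_L\,\mu\big(\UU_{R_1r}(\supp\chi)\big).$$
\end{lemm}

\begin{proof}
Fix $x\in\supp\mu$ and write $m(t)=\mu(B(x,t))$. Put
$$\mathcal N(x,t)=\frac{\kappa\,t^{2-d}m(t)}{S(x,t)},\qquad \mathcal N_0=\frac{(d-2)q}{1+q}.$$
By \eqref{jensen}, $\mathcal N=\partial\log S/\partial\log t$. Suppose that $\mathcal N(x,\cdot)\le\mathcal N_0$ on $[t_1,t_2]$. Writing $m(t)=m(t_1)+\int_{[t_1,t)}dm$, and using Fubini and the monotonicity of $S$, we get
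\begin{align*}
\log\frac{S(x,t_2)}{S(x,t_1)}&\le\frac1{d-2}\Big(\mathcal N_0+\int_{[t_1,t_2)}\frac{\kappa\,\tau^{2-d}}{S(x,\tau)}\,dm(\tau)\Big)\\
&\le\frac q{1+q}\Big(1+\log\frac{m(t_2)}{m(t_1)}\Big).
\end{align*}
That is,
\begin{equation}\label{mono}
Y(x,t_1)\ge Y(x,t_2)-q.
\end{equation}

Let $E$ be the set of $x\in\supp\chi\cap\supp\mu$ such that $\mathcal N(x,t)>\mathcal N_0$ for some $t\in[r',r]$, and let $t(x)$ be the supremum of these $t$. By Vitali's lemma there are finitely many disjoint balls $B_i=B(x_i,t_i)$, with $t_i=t(x_i)$ non-increasing in $i$, such that each $x\in E$ lies in some $3B_i$ with $t_i\ge t(x)/2$.

Let $U_i=\sup_{200RB_i}u$. We have $t_i^{d-2}S(x_i,t_i)\lesssim\mu(B_i)$. If $R_1t_i\le r$, then $U_i\lesssim S(x_i,t_i)$, because $\mathcal N(x_i,\cdot)\le\mathcal N_0$ on $(t_i,r]$. For the other $i$, \eqref{jensen} gives $t_i^{d-2}U_i\lesssim\mu(R_1B_i)$, and these balls $R_1B_i$ have bounded overlap. Hence
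\begin{equation}\label{sumU}
\sum_it_i^{d-2}U_i\lesssim\mu\big(\UU_{R_1r}(\supp\chi)\big).
\end{equation}

Take $(1/t_i)$-Lipschitz functions $\chi_{3B_i}\le\varphi_i\le\chi_{4B_i}$, and set $\psi_i=\varphi_i\prod_{l<i}(1-\varphi_l)$. Only boundedly many larger balls $4B_l$ of each dyadic size meet $4B_i$. So $\psi_i$ is $(C/t_i)$-Lipschitz. Put $y_i=\log(U_i/t_i^\gamma)$. By Proposition \ref{prop1}, with radius $200t_i$,
$$\int\chi\psi_i\,\big(Y(x,r')-y_i\big)\,d\mu\ge-C_L\,t_i^{d-2}U_i.$$
If $x\in\supp\chi\cap\supp\mu$ and $\psi_i(x)>0$, then $\mathcal N(x,\cdot)\le\mathcal N_0$ on $(t_i',r]$, where $t_i'=\min(2t_i,r)$. So by \eqref{mono},
$$Y(x,r)\le y_i+C+q\log\frac{t_i^{d-2}U_i}{\mu(B(x,t_i'))}.$$
By Lemma \ref{lemdoub}(b), $\int\chi\psi_i\,(Y(x,r)-y_i)\,d\mu\lesssim t_i^{d-2}U_i$. Finally, $1-\sum_i\psi_i$ vanishes on $E$, and off $E$ we can apply \eqref{mono} on all of $[r',r]$. Adding up and using \eqref{sumU} proves the lemma.
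\end{proof}

\subsection{A function with no drift}

Fix a Lipschitz function $\chi\ge0$, supported in $B(0,1)$, whose translates by $d^{-1}\mathbb Z^d$ add up to $1$. Fix also $j_1\geq2$ with $R_1r_{j_1}\le1$.

\begin{lemm}\label{lemnodrift}
There is a bounded subharmonic $u\ge0$ in $B(0,5)$ such that $\int\chi\,d\mu=1$ and $\int\chi Y_j\,d\mu\le C$ for all $j\ge j_1$.
\end{lemm}

\begin{proof}
Fix a large integer $T$ and set $\ve=1/T$. Some harmonic measure $\mu$ has dimension larger than $s-\ve$. Let $u$ be its Green function. There is a compact set $F$, with $\mu(F)>0$, on which $u=0$ and $r^{d+1}\le\mu(B(x,r))\le r^{s-\ve}$ for small $r$. By Lemma \ref{lemgrowth}, $Y_j\le C\ve j+O(1)$ on $F$, and Lemma \ref{lemsteep} applies. Telescoping, for $j_0$ and then $N$ large,
\begin{equ<|begin_of_file|>ation}\label{tele}
\sum_{j=j_0}^N\int_F(Y_{j+T}-Y_j)\,d\mu\lesssim N\mu(F).
\end{equation}

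For each $j$, consider the balls $B=B(z,r_j)$, $z\in d^{-1}r_j\mathbb Z^d$, which meet $F$, and the functions $\phi_B=\chi((\cdot-z)/r_j)$. By Lemma \ref{lemunif}, if $C_2=C_2(d)$ is large, then
$$a_B:=\int\phi_B(Y_{j+T}-Y_j)\,d\mu+C_2\,\mu(2R_1B)\ge\mu(2R_1B).$$
The functions $Y_{j+T}-Y_j$ are bounded in $L^2(\mu)$ near $F$, uniformly in $j$, by \eqref{basic} and Lemma \ref{lemdoub}(a). Also $\mu(\UU_{2r_j}(F)\setminus F)\to0$. So \eqref{tele} implies that $\sum_j\sum_Ba_B\lesssim N\mu(F)$.

Call $B$ steep if $j$ is steep for some $x\in B\cap F$. By Lemma \ref{lemsteep}, the sum of $\int\phi_B\,d\mu$ over the steep balls is at least $c_0N\mu(F)$. Hence some steep ball satisfies $a_B\lesssim\int\phi_B\,d\mu$.

We rescale this ball to $B(0,1)$ and normalize, obtaining $u_T$ with $\int\chi\,d\mu_T=1$ and $\mu_T(B(0,2R_1))\lesssim1$. Steepness and \eqref{jensen} give $u_T\lesssim1$ in $B(0,5)$. By Lemma \ref{lemdoub}(b) we have $\int\chi Y_0\,d\mu_T\le C$, where $Y$ now refers to $u_T$. Thus $\int\chi Y_T\,d\mu_T\le C$. By Lemma \ref{lemunif},
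$$\int\chi Y_j\,d\mu_T\le C\qquad\text{for }j_1\le j\le T.$$

Let $u$ be a limit in $L^1_{loc}(B(0,5))$ of a subsequence of $u_T$, so that $\mu_T\to\mu$ weakly. Spherical means dominate solid means. So if $x_T\to x$, the lower limit of $Y_j(x_T)$, computed for $u_T$, is at least
$$(1+q)\log S(x,r_j/2)-q\log\mu(B(x,2r_j))-C,$$
computed for $u$. By Lemma \ref{lemdoub}(a), the integral of this expression against $\chi\mu$ is at least $\int\chi Y_j\,d\mu-C$. For fixed $j$, the negative parts of $Y_j$ are bounded in $L^2(\chi\mu_T)$, by \eqref{basic} and Lemma \ref{lemdoub}(a). The lemma now follows from Fatou's lemma for weakly convergent measures.
\end{proof}

\subsection{The variance estimate}

Let $u$ be given by Lemma \ref{lemnodrift} and set $\nu=\chi\mu$. From now on the constants may depend on $u$. By Lemmas \ref{lemunif} and \ref{lemnodrift}, $|\int Y_j\,d\nu|\le C$ for all $j\ge j_1$. Let $\varphi$ be $e^i$-Lipschitz with $|\varphi|\le1$. Applying Lemma \ref{lemunif} to both weights $\chi(1\pm\varphi)/2$, we get
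\begin{equation}\label{orth}
\Big|\int\varphi\,(Y_k-Y_i)\,d\nu\Big|\le C\qquad\text{for }j_1\le i\le k.
\end{equation}

Let $N$ be large and put $H=\log N$. Let $G$ be the set of $x\in\supp\nu$ such that
$$\mu(B(x,r_{i-2}))\le N^{10}\mu(B(x,r_{i+2}))\qquad\text{for }j_1\le i\le N.$$
By Lemma \ref{lemdoub}(a), $\nu(G^c)\lesssim N^{-9}$. For $x,y\in G$ and $j_1\le i\le N$, \eqref{basic} gives $|Y_{i+1}(x)-Y_i(x)|\lesssim H$, and also $|Y_i(x)-Y_i(y)|\lesssim H$ if $|x-y|\le r_i$. Moreover, $Y_{j_1}$ is bounded on $\supp\nu$. Chaining these estimates,
$$|Y_i(x)-Y_i(y)|\lesssim H\,(1+e^i|x-y|)\qquad\text{for }x,y\in G.$$
Hence the function $Z_i(x)=\inf_{y\in G}\big(Y_i(y)+CHe^i|x-y|\big)$ is $CHe^i$-Lipschitz and satisfies $|Z_i-Y_i|\lesssim H$ on $G$.

Let $\Delta_i$ be the function $Z_i-Z_{i-1}$ truncated at the levels $\pm C'H$, with $C'$ so large that the truncation has no effect on $G$. For $j_1\le j<k\le N$ we have, on $G$,
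$$(Z_k-Z_j)^2=\sum_{i=j+1}^k\big(\Delta_i^2+2\Delta_i(Z_k-Z_i)\big).$$
Since $\|Y_k-Y_i\|_{L^2(\nu)}\lesssim N$ and $\nu(G^c)\lesssim N^{-9}$, \eqref{orth} yields
$$\Big|\int_G\Delta_i(Z_k-Z_i)\,d\nu\Big|\le\Big|\int\Delta_i(Y_k-Y_i)\,d\nu\Big|+CH^2\lesssim H^2.$$
Therefore $\int_G(Z_k-Z_j)^2d\nu\lesssim H^2(k-j)$. The dyadic splitting of Rademacher and Menshov then gives
$$\int_G\max_{j_1\le k\le N}Z_k^2\,d\nu\lesssim N(\log N)^4.$$
On $G$, by \eqref{defY} and \eqref{basic}, $f_k+\gamma k\le Y_k+CH$. So, by Chebyshev's inequality,
$$\nu\Big(\Big\{\max_{j_1\le k\le N}(f_k+\gamma k)>\sqrt N(\log N)^3\Big\}\Big)\lesssim(\log N)^{-2}.$$
We take $N=2^l$ and apply the Borel--Cantelli lemma. For $\nu$-a.e.\ $x$ we obtain $S(x,r)\le r^{2-d}h^*(r)$ for all small $r$, and this holds uniformly on some compact set of positive measure. So $r^{2-d}h^*(r)$ is attained, and Theorem \ref{teo2} follows from \eqref{realized}. \qed

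\end{document}
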